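# Hamiltonian Cycles Can Be Approximately Counted in Time $O(1.733^n)$: Counting and Uniform Generation for Large Parity Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problems of counting and uniformly generating the Hamiltonian cycles of an $n$-vertex graph. For undirected graphs, the existence of such a cycle has been known since 2010 to be decidable in time $O(1.657^n)$. For counting and generation, the best general algorithms we know of take time $2^{n-o(n)}$, even when a constant error is allowed.

We show that the Hamiltonian cycles of every undirected graph, and of every directed bipartite graph, can be counted with relative error $\varepsilon$ in randomized time $3^{n/2+o(n)}\varepsilon^{-2}=O(1.733^n\varepsilon^{-2})$. They can also be generated uniformly in time $3^{n/2+o(n)}$. As in the FPRAS for #NFA of Arenas, Croquevielle, Jayaram and Riveros, the exponentially large sets of words in an unrolled automaton are replaced by random sketches. We encode Hamiltonian cycles as the words of a parity automaton with about $3^{n/2}$ states. We then show that the words of any parity automaton of size $m$ and length $\ell$ can be approximately counted in time $m\cdot 2^{O(\sqrt{\ell\log\ell})}$. The dependence on $m$ is linear because our large sketches are never listed: only the parity with which they reach each state is stored.

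## 1. Introduction

Few problems have shaped the study of exact exponential algorithms as much as Hamiltonicity. The dynamic programs of Bellman [4] and of Held and Karp [18] solve it in time $2^n n^{O(1)}$. The base 2 stood for almost fifty years, until Björklund [7] lowered it to $1.657$ for undirected graphs. For directed bipartite graphs it was later lowered to $1.888$ [12], and then to $\sqrt3$ [10].

Existence is often only the first question about a set of solutions. One also wants to know how many there are and what a typical one looks like. The classical dynamic program answers both questions, but the faster algorithms do not. They rely on cancellations in a field of small characteristic, so they can tell zero from nonzero, or compute a residue [9, 10], but they do not reveal the magnitude of the count.

The fastest general counting algorithm we know of, due to Li [21], takes time $2^{n-\Omega(\sqrt n)}$. A base below 2 is known when the graph has at most $d^n$ Hamiltonian cycles for a constant $d$ [10], and there is an FPRAS when the minimum degree is at least $(1/2+\Omega(1))n$ [16]. Reductions from approximate counting to decision are known for several other problems [14, 15]. To the best of our knowledge, it was open whether the Hamiltonian cycles of an arbitrary undirected graph can be counted within a factor of two, or sampled almost uniformly, in time $O(c^n)$ for some $c<2$. We answer both questions affirmatively.

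Our algorithm shares its layered structure with the FPRAS for #NFA of Arenas, Croquevielle, Jayaram and Riveros [2]. They reduce a counting problem to counting the words of an automaton, unroll the automaton, and replace the set of words reaching each vertex by a random sample. A union bound shows that these samples answer exponentially many later questions correctly. The idea has since been applied to grammars [22], network reliability [17] and total variation distance [5].

In those works the automaton or circuit has polynomial size, and a polynomial overhead is harmless. Our automaton has about $3^{n/2}$ states, so even a quadratic overhead would be worse than the classical algorithm. We therefore use two kinds of sketches. *Implicit* sketches are very large random sets of words, stored with one bit per state, and they give rough estimates for all prefixes at once. These estimates guide the construction of small *explicit* sketches, layer by layer, which give an accurate count.

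**Proviso.** We do not obtain exact counts, we do not treat general directed graphs, and for undirected graphs we do not reach the base $1.657$ known for decision. Our algorithms use exponential space. Several ingredients are adapted from earlier work and are credited in Section 3. The proofs are self-contained apart from the inequalities of Chebyshev and Hoeffding.

**Organization of the paper.** Section 2 fixes the terminology. Section 3 defines parity automata and states the main results, and Section 4 derives the applications to Hamiltonian cycles. Section 5 constructs the automaton. Section 6 gives the counting and generation algorithms, and Section 7 lists some open questions. A routine algebraic verification is deferred to Appendix A.

## 2. Preliminaries

We write $[n]=\{1,\dots,n\}$, take logarithms to base 2, and denote the empty word by $\lambda$. Graphs are simple. We work on a word RAM that can draw a uniform integer from a given range.

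### 2.1 Relations and problems

As in [2, 20], a problem is a relation $R$, and $W_R(x)$ is the finite set of solutions for an input $x$. We consider two tasks.

- $\mathrm{COUNT}(R)$: given $x$, compute $|W_R(x)|$.
- $\mathrm{GEN}(R)$: given $x$, produce a uniformly random element of $W_R(x)$.

In the relation $\mathrm{HC}$, the input is an undirected graph and the solutions are its Hamiltonian cycles, viewed as sets of edges.

It is convenient to work with a more general relation $\mathrm{ALT}$. Its input is a pair of graphs $(G_1,G_2)$ on the vertex set $V=[n]$, where $n\ge4$ is even. A solution is a pair $(M_1,M_2)$, where $M_i$ is a perfect matching of $G_i$ and $M_1\cup M_2$ is a single cycle through all of $V$.

### 2.2 Approximate counting and uniform generation with advice

Let $\varepsilon,\delta\in(0,1)$. We say that $\mathrm{COUNT}(R)$ *can be approximated in time* $t$ if a randomized algorithm running in time $O(t\,\varepsilon^{-2}\log(2/\delta))$ returns a number $Z$ with
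$$\Pr\big(\,|Z-|W_R(x)||\le\varepsilon|W_R(x)|\,\big)\ge1-\delta .$$

For generation we use a variant of the Las Vegas generators with preprocessing of [2]. A generator has two independent sources of randomness: a table of *advice* and its own coins. An entry of the table is computed when it is first consulted, and is then stored.

We say that $\mathrm{GEN}(R)$ *can be solved in time* $t$ if there is a generator running in time $O(t\log(2/\delta))$, including the computation of the entries it consults, whose table is *good* with probability at least $1-\delta$. For every good table we require the following.

1. If $W_R(x)=\emptyset$, the generator returns $\bot$.
2. Otherwise it returns **fail** with probability at most $1/2$. Conditioned on not failing, its output is exactly uniform on $W_R(x)$.

Repeated calls with the same good table give independent samples.

## 3. Parity automata: definitions and our main results

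**Definition 3.1.** A *parity automaton* $A$ of length $\ell$ consists of nonempty disjoint layers of states $Q_0,\dots,Q_\ell$, an initial state in $Q_0$, a final state in $Q_\ell$, and transitions between consecutive layers, each labelled by a symbol. A *run* is a path from the initial state to the final state. The language $\mathcal L(A)$ is the set of words that label an odd number of runs. The *size* of $A$ is its number of states plus its number of transitions.

Our first result concerns arbitrary parity automata.

**Theorem 3.2.** *Given a parity automaton $A$ over $\{0,1\}$ of size $m$ and length $\ell\ge2$, the number $|\mathcal L(A)|$ can be approximated, and a uniform word of $\mathcal L(A)$ can be generated, in time*
$$m\cdot2^{O(\sqrt{\ell\log\ell})}.$$

This bound is meant for automata that are exponentially large compared with their length. Our second result provides one.

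**Proposition 3.3.** *Given an input $(G_1,G_2)$ of $\mathrm{ALT}$, one can construct in time $3^{n/2}n^{O(1)}$ a parity automaton of length $n$ and size $O(n^43^{n/2})$ over the alphabet $V$, with the following properties.*

1. *Its accepted words are in bijection with $W_{\mathrm{ALT}}(G_1,G_2)$, and a word can be decoded in polynomial time.*
2. *Each transition is tagged with an edge of $G_1$ or $G_2$, and runs with the same label have the same sequence of tags. If the label encodes a solution $(M_1,M_2)$, the tags are its $n$ edges.*

To pass to the binary alphabet, replace each transition by a path on new states that spells its symbol in $\lceil\log n\rceil$ bits. This preserves the number of runs on each word, multiplies the size by $O(\log n)$, and gives length $\ell=n\lceil\log n\rceil$. Theorem 3.2 then yields our main result.

**Theorem 3.4.** *$\mathrm{COUNT}(\mathrm{ALT})$ can be approximated, and $\mathrm{GEN}(\mathrm{ALT})$ can be solved, in time $3^{n/2}\cdot2^{O(\sqrt n\log n)}$.*

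Acceptance by parity is essential for this encoding. Raz and Spieker [24] showed that the nondeterministic communication complexity of testing whether two perfect matchings form a Hamiltonian cycle is $\Omega(n\log\log n)$. An NFA that reads $M_1$ and then $M_2$ therefore needs superexponentially many states in general.

**On the relationship with known techniques.** Cygan, Kratsch and Nederlof [12] proved that the matrix recording which pairs of perfect matchings form a Hamiltonian cycle has rank $2^{n/2-1}$ over $\mathbb F_2$. Section 5.1 rederives the upper bound on this rank using the standard spin representation of a Clifford algebra, so that adding an edge becomes a sparse operation. The order in which our automaton reads a matching comes from the algorithms for counting perfect matchings of Björklund [6] and of Cygan and Pilipczuk [13]. The bound $3^{n/2}$ also arises for the decision problem from Nederlof's narrow cut factorization [23], where it is obtained by evaluating determinants.

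Our implicit sketches are random product sets. Such sets are used for rough counting by Beame et al. [3] and by Dell, Lapinskas and Meeks [15], and Lemma 6.1 is a parity version of their argument. Björklund, Dell and Husfeldt [8] used random restrictions to make a number of solutions odd. The explicit sketches are a particle method in the spirit of [1, 17], and the possibility of turning rough estimates into accurate ones goes back to Sinclair and Jerrum [25]. A different route to faster exponential-time approximate counting, through bounded self-reductions, appears in [11].

The reduction of [15] has an overhead exponential in the number of parts of a solution, so it is too expensive with one part per vertex. We divide a solution into about $\sqrt n$ parts instead. This requires an algorithm that tolerates an arbitrary list of allowed values for each part. Determinant-based algorithms do not offer this in any evident way, but an automaton does.

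## 4. Applications of the Main Results

### 4.1 Undirected graphs

**Corollary 4.1.** *$\mathrm{COUNT}(\mathrm{HC})$ can be approximated, and $\mathrm{GEN}(\mathrm{HC})$ can be solved, in time $3^{n/2}2^{O(\sqrt n\log n)}=O(1.733^n)$. The same holds for Hamiltonian paths.*

*Proof.* Let $G$ have $n\ge3$ vertices. If $n$ is even, take $G_1=G_2=G$. Each Hamiltonian cycle splits into an ordered pair of perfect matchings in exactly two ways.

If $n$ is odd, replace some vertex $x$ by two new vertices $x'$ and $x''$. Let $G_1$ be $G-x$ together with the edge $x'x''$. Let $G_2$ be $G-x$ together with the edges $x'y$ and $x''y$ for all neighbours $y$ of $x$. Every solution has $x'x''\in M_1$, and contracting this edge gives a Hamiltonian cycle of $G$. Conversely, a Hamiltonian cycle of $G$ gives exactly two solutions, according to which of its two neighbours of $x$ is joined to $x'$.

In both cases the map from solutions to cycles is two-to-one, so Theorem 3.4 applies. Finally, the Hamiltonian paths of $G$ correspond bijectively to the Hamiltonian cycles of $G$ with a universal vertex added. ∎

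### 4.2 Directed bipartite graphs

**Corollary 4.2.** *The directed Hamiltonian cycles of a directed bipartite graph can be approximately counted and uniformly generated in time $3^{n/2}2^{O(\sqrt n\log n)}$.*

*Proof.* We may assume that $n\ge4$ and that the two sides have equal size. Let $G_1$ consist of the arcs from left to right and $G_2$ of the arcs from right to left, with directions forgotten. The solutions of $(G_1,G_2)$ correspond bijectively to the directed Hamiltonian cycles. ∎

The base $\sqrt3$ equals that of the decision algorithm in [10].

### 4.3 Tours with lengths and weights

**Corollary 4.3.** *Let $G$ be an undirected graph on $n$ vertices.*

1. *Suppose the edges have integer lengths in $\{0,\dots,\tau\}$, where $\tau\geq 1$. The Hamiltonian cycles whose length is at most a given bound can be approximately counted and uniformly generated in time $\tau\cdot3^{n/2+o(n)}$.*
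2. *Suppose the edges have positive integer weights $\omega_e\le2^B$, where $B=o(n/\log n)$. Then $\sum_H\prod_{e\in H}\omega_e$, summed over the Hamiltonian cycles $H$, can be approximated in time $3^{n/2+o(n)}$. In the same time, a cycle can be generated with probability proportional to its term.*

*Proof.* Use the reduction of Corollary 4.1. Copied edges inherit their lengths and weights, and $x'x''$ has length 0 and weight 1.

For (1), add to the automaton a counter for the total length of the tags. Drop the transitions on which the counter exceeds the bound, and merge the copies of the final state. By Proposition 3.3(2), the runs on a given word are either all kept or all removed. The size grows by a factor $O(n\tau)$.

For (2), follow each transition tagged $e$ by its own deterministic gadget of size $O(B)$, which reads a $B$-bit number and checks that it is less than $\omega_e$. By Proposition 3.3(2), a solution now corresponds to exactly $\prod_e\omega_e$ accepted words. The binary length is $\ell=n(\lceil\log n\rceil+B)$, so $\sqrt{\ell\log\ell}=o(n)$. ∎

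## 5. Fingerprints of Matchings, and their Implications for the Relation ALT

This section proves Proposition 3.3. Let $n=2h$. Fix the auxiliary perfect matching
$$X=\{\{2j-1,2j\}: j\in[h]\},$$
whose members we call *pairs*. They need not be edges of the input graphs. A vertex $v$ lies in pair number $j(v)=\lceil v/2\rceil$, and $\bar v$ is the other vertex of that pair.

### 5.1 Fingerprints

Let $\mathcal R$ be the vector space over $\mathbb F_2$ with basis $\{z_I: I\subseteq[h-1]\}$. For $j\in[h-1]$, define linear operators $x_j$ and $\partial_j$ by
$$x_jz_I=\begin{cases}z_{I\cup\{j\}}&j\notin I,\\0&j\in I,\end{cases}\qquad\qquad \partial_jz_I=\begin{cases}z_{I\setminus\{j\}}&j\in I,\\0&j\notin I.\end{cases}$$
Define a bilinear form by $\langle z_I,z_J\rangle=1$ if $J=[h-1]\setminus I$, and $\langle z_I,z_J\rangle=0$ otherwise. It is symmetric and nondegenerate.

Put $\sigma_j=\partial_1+\dots+\partial_j$, with $\sigma_0=0$, and write $1$ for the identity operator. Associate an operator with each vertex:
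$$D_{2j-1}=x_j+\sigma_{j-1},\qquad D_{2j}=x_j+\sigma_j+1\qquad(j<h),$$
$$D_{n-1}=\sigma_{h-1},\qquad D_n=1.$$
For a set $C\subseteq V$ of even size, let
$$E_C=\sum_{v\in C}D_v+\frac{|C|}{2}\cdot1 .$$
If $C$ is a disjoint union of two-element sets $e$, then $E_C$ is the sum of the operators $E_e$. The next lemma, proved in Appendix A, contains everything else we need.

**Lemma 5.1.** *Let $C,C'\subseteq V$ have even size, and let $u\ne v$ be vertices.*

1. *$E_CE_{C'}+E_{C'}E_C=|C\cap C'|\cdot1$. In particular, $E_C$ and $E_{C'}$ commute when $|C\cap C'|$ is even.*
2. *$E_{uv}^2=0$.*
3. *$\langle E_Cf,g\rangle=\langle f,E_Cg\rangle$ for all $f,g\in\mathcal R$.*
4. *$E_ez_\emptyset=0$ for every $e\in X$.*
5. *$E_{uv}z_I$ is a sum of at most $n$ basis vectors $z_J$, each with $J\subseteq I\cup\{j(u),j(v)\}$.*

Call $f\in\mathcal R$ a *fingerprint* of a perfect matching $M$ of $V$ if $f\neq0$ and $E_ef=0$ for every $e\in M$. By Lemma 5.1(4), $z_\emptyset$ is a fingerprint of $X$. Fingerprints are easy to update.

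**Lemma 5.2.** *Let $f$ be a fingerprint of $M$, and let $uu'$ and $vv'$ be distinct edges of $M$. Then $E_{uv}f$ is a fingerprint of the matching obtained by replacing these two edges with $uv$ and $u'v'$.*

*Proof.* By Lemma 5.1(1), $E_{uu'}E_{uv}f=f+E_{uv}E_{uu'}f=f$. Hence $E_{uv}f\ne0$.

If $e\in M$ is one of the unchanged edges, then $E_e$ commutes with $E_{uv}$, so $E_eE_{uv}f=0$. Also $E_{uv}E_{uv}f=0$ by Lemma 5.1(2).

Finally, $E_{uv}+E_{u'v'}=E_{uu'}+E_{vv'}$, and this operator annihilates $f$. So $E_{u'v'}f=E_{uv}f$. Since $E_{u'v'}$ and $E_{uv}$ commute, we get $E_{u'v'}E_{uv}f=E_{uv}^2f=0$. ∎

Fingerprints also detect Hamiltonicity.

**Lemma 5.3.** *Let $f$ and $g$ be fingerprints of $M_1$ and $M_2$. Then $\langle f,g\rangle=1$ if and only if $M_1\cup M_2$ is a single cycle through all of $V$.*

*Proof.* Suppose first that $M_1\cup M_2$ is disconnected, and let $C$ be the vertex set of one component. Then $C$ is a disjoint union of edges of $M_1$, and also of edges of $M_2$, so $E_Cf=E_Cg=0$. Choose a two-element set $e$ with exactly one vertex in $C$. By Lemma 5.1(1) and (3),
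$$\langle f,g\rangle=\langle f,(E_CE_e+E_eE_C)g\rangle=\langle E_Cf,E_eg\rangle+\langle f,E_eE_Cg\rangle=0 .$$

Now suppose the union is a cycle $v_1,\dots,v_n$, numbered so that $v_1v_2\in M_1$. For $k\in[h-1]$, put
$$C_k=\{v_1,\dots,v_{2k}\},\qquad e_k=v_{2k}v_{2k+1}\in M_2 .$$
Then $E_{C_k}f=0$, and $|C_j\cap e_k|$ is odd exactly when $j=k$. The operators $E_{e_k}$ commute with each other, so for $I\subseteq[h-1]$ we may define $f_I=\big(\prod_{k\in I}E_{e_k}\big)f$. By Lemma 5.1(1),
$$E_{C_j}f_I=\begin{cases}f_{I\setminus\{j\}}&j\in I,\\0&j\notin I.\end{cases}$$

The vectors $f_I$ are linearly independent. Indeed, given a nontrivial relation among them, choose an inclusion-maximal $I$ occurring in it and apply $\prod_{j\in I}E_{C_j}$. This gives $f=0$, a contradiction. There are $2^{h-1}=\dim\mathcal R$ such vectors, so they form a basis.

If $k\in I$, then $\langle f_I,g\rangle=\langle f_{I\setminus\{k\}},E_{e_k}g\rangle=0$. Thus $g$ is orthogonal to every $f_I$ with $I\neq\emptyset$. Since $g\ne0$ and the form is nondegenerate, $\langle f_\emptyset,g\rangle=\langle f,g\rangle=1$. ∎

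### 5.2 Reading a perfect matching

We read a perfect matching $M$ of a graph $G$ by following the alternating cycles of $M\cup X$. The vertices seen so far then always form a union of pairs.

A *position* is either the final position $\top$ or a triple $(P,s,t)$. Here $P\subseteq[h]$ is the set of visited pairs, and $s\neq t$ are vertices in these pairs: the start of the current alternating cycle and its current end. The initial position is $(\{1\},1,2)$.

At position $(P,s,t)$, a symbol $v\in V$ is *legal* if $tv$ is an edge of $G$ and one of the following two cases applies. We then say that the edge $tv$ is *read*.

- **Extension:** $j(v)\notin P$. The next position is $(P\cup\{j(v)\},s,\bar v)$, and the operator of this step is $E_{tv}$.
- **Closure:** $v=s$. If $P=[h]$, the next position is $\top$. Otherwise it is $(P\cup\{j\},2j-1,2j)$, where $j=\min([h]\setminus P)$. The operator of this step is the identity.

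A word is legal if all its symbols are legal in turn. For a legal word $w$, let $f(w)$ be the result of applying the operators of its steps, in order, to $z_\emptyset$.

**Lemma 5.4.** *The legal words of length $h$ are in bijection with the perfect matchings of $G$, where a word corresponds to the set of edges it reads. Each such word $w$ ends at $\top$, and $f(w)$ is a fingerprint of its matching.*

*Proof.* We claim that after a legal word $w$ of length $\alpha<h$, the position $(P,s,t)$ satisfies the following.

1. $|P|=\alpha+1$.
2. The edges read form a matching that covers exactly the vertices of the pairs in $P$ other than $s$ and $t$.
3. $f(w)$ is a fingerprint of the perfect matching formed by the edges read, the set $\{s,t\}$, and the pairs outside $P$.

This holds initially, as $z_\emptyset$ is a fingerprint of $X$. Both kinds of step preserve (1) and (2). An extension replaces $ts$ and $v\bar v$ by $tv$ and $s\bar v$, so it preserves (3) by Lemma 5.2. A closure changes neither the matching in (3) nor the vector.

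After $h-1$ steps we have $P=[h]$, so the last step must be a closure. The edges read then form a perfect matching of $G$ with fingerprint $f(w)$.

Conversely, let $M$ be a perfect matching of $G$, and suppose all edges read so far belong to $M$. By (2), the partner of $t$ in $M$ is either $s$ or a vertex of an unvisited pair. It is therefore legal, and it is the only symbol that reads an edge of $M$. So exactly one legal word reads $M$. ∎

### 5.3 Constructing the automaton

*Proof of Proposition 3.3.* We first build a layered graph $B(G)$ that computes $f(w)$.

For $\alpha<h$, its layer $\alpha$ consists of the states $((P,s,t),I)$ with $|P|=\alpha+1$ and $I\subseteq P\cap[h-1]$. Its layer $h$ consists of the states $(\top,I)$ with $I\subseteq[h-1]$. The initial state is $((\{1\},1,2),\emptyset)$.

Suppose that $v$ is legal at position $p$, leads to position $p'$, and has operator $O$. For each state $(p,I)$ and each $z_J$ occurring in $Oz_I$, add a transition from $(p,I)$ to $(p',J)$. Label it $v$ and tag it with the edge read. By Lemma 5.1(5), $(p',J)$ is a state, and each state has at most $n^2$ outgoing transitions. There are at most $3^h$ choices of sets $I\subseteq P\subseteq[h]$, so $B(G)$ has size $O(n^43^h)$.

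Consider the paths labelled $w$ from the initial state to $(\top,I)$. If $w$ is not legal, there are none. If $w$ is legal, then by induction on the layers their number modulo 2 is the coefficient of $z_I$ in $f(w)$.

The required automaton is $B(G_1)$ followed by $B(G_2)$ with all its transitions reversed. The state $(\top,I)$ of $B(G_1)$ is identified with the state $(\top,[h-1]\setminus I)$ of $B(G_2)$. The final state is the initial state of $B(G_2)$.

Consider the word formed by $w_1\in V^h$ followed by the reversal of $w_2\in V^h$. It labels no run unless $w_1$ is legal for $G_1$ and $w_2$ is legal for $G_2$. In that case its number of runs is congruent to $\langle f(w_1),f(w_2)\rangle$ modulo 2. Lemmas 5.3 and 5.4 now give property (1). Property (2) holds because $w_1$ and $w_2$ determine all positions along a run, and hence all tags. ∎

## 6. Parity Automata Admit Approximate Counting in Time Linear in their Size

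This section proves Theorem 3.2. Let $\mathcal L=\mathcal L(A)\subseteq\{0,1\}^\ell$. For a word $u$ of length at most $\ell$, let $\mathcal L_u$ be the set of words of $\mathcal L$ that begin with $u$. Thus $\mathcal L_\lambda=\mathcal L$, and $|\mathcal L_u|=|\mathcal L_{u0}|+|\mathcal L_{u1}|$ when $|u|<\ell$.

### 6.1 An overview of the algorithmic techniques

A sketch in the sense of [2] is an explicit list of sampled words. Listing even one word per state, together with the set of states that the word reaches, could cost order $m^2$. We can afford to list only a number of words that is independent of $m$.

So small a list works if we know roughly how many accepted words extend each prefix, because we can then sample prefixes in proportion to their importance. To obtain this information we use much larger sketches that are never listed. We cut the positions into blocks, keep a random subset of the possible contents of each block, and take all concatenations. One pass through the automaton gives the parity of the number of accepted words in this set. If the parity is often odd although few words are kept, there must be many accepted words. The converse holds up to a factor exponential only in the number of blocks.

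Short blocks make the estimate rough, and long blocks make the pass slow. Blocks of length $\sqrt{\ell\log\ell}$ balance the two costs.

### 6.2 The algorithm template

Set
$$b=\big\lceil\sqrt{\ell\log\ell}\,\big\rceil,\qquad r=\lceil\ell/b\rceil,\qquad c=(2b+2)^r,\qquad\Lambda=2^{r+2}c,$$
$$T=16^{r+1}(2\ell+3),\qquad\kappa=\lceil16\,\ell\Lambda/\varepsilon^2\rceil .$$
Then $b\le\ell$ and $br\le2\ell$. Each of $\ell$, $2^b$, $(b+1)^r$, $\Lambda$ and $T$ is at most $2^{O(\sqrt{\ell\log\ell})}$.

> **Algorithm 1: template**
>
> 1. Draw the implicit sketches. They define a rough estimate $U(u)$ of $|\mathcal L_u|$ for every prefix $u$, which is evaluated only when needed.
> 2. For $\alpha=0,\dots,\ell$, compute a number $N_\alpha$ and a list $S_\alpha$ of $\kappa$ words of length $\alpha$, with repetitions allowed.
> 3. Estimate $|\mathcal L|$ from $N_\ell$ and $S_\ell$.

### 6.3 Computing a rough estimate for a prefix

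Divide the $\ell$ positions into $r$ consecutive blocks of length at most $b$. A *profile* is a vector $k\in\{0,\dots,b\}^r$, and we write $|k|=k_1+\dots+k_r$.

A *random $k$-box* is a set of concatenations $Y=Y_1Y_2\cdots Y_r$, where each possible content of block $i$ is placed in $Y_i$ independently with probability $2^{-k_i-1}$. For $K\subseteq\{0,1\}^\ell$, let
$$p_K(k)=\Pr\big(|K\cap Y|\text{ is odd}\big).$$

**Lemma 6.1.** *Let $K\subseteq\{0,1\}^\ell$.*

1. *Every profile $k$ satisfies $p_K(k)\le|K|\,2^{-|k|-r}$.*
2. *If $K\ne\emptyset$, some profile $k$ satisfies both $|K|\le c\,2^{|k|}$ and $p_K(k)\ge4^{-r}$.*

*Proof.* Each word lies in $Y$ with probability $2^{-|k|-r}$, which gives (1).

For (2), we first choose the profile. We define nonempty sets $K_r,K_{r-1},\dots,K_0$, where $K_i$ consists of contents of the first $i$ blocks. Start with $K_r=K$. Given $K_i$, define the degree of a content $u$ of the first $i-1$ blocks to be the number of strings $y$ with $uy\in K_i$. Sort the words of positive degree into $b+1$ classes according to $\lfloor\log(\text{degree})\rfloor$. The words of some class are the prefixes of at least a fraction $1/(b+1)$ of $K_i$. Let $K_{i-1}$ be this class, and let $k_i$ be its value.

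Every word of $K_{i-1}$ then has at least $2^{k_i}$ continuations in $K_i$, and
$$|K_i|\le(b+1)\,2^{k_i+1}|K_{i-1}| .$$
Since $K_0=\{\lambda\}$, multiplying these inequalities gives $|K|\le c\,2^{|k|}$.

Now generate the $k$-box in two rounds. In the first round, place each content of block $i$ in $Y_i'$ with probability $2^{-k_i}$. In the second, obtain $Y_i$ by keeping each member of $Y_i'$ with probability $1/2$.

Condition on $Y_1',\dots,Y_{i-1}'$, and suppose that their concatenation contains a word of $K_{i-1}$. Fix one such word. The set $Y_i'$ contains one of its continuations in $K_i$ with probability at least $1-(1-2^{-k_i})^{2^{k_i}}\ge1/2$. Hence $J=K\cap Y_1'\cdots Y_r'$ is nonempty with probability at least $2^{-r}$.

It remains to show that, for a fixed nonempty $J$, the second round leaves an odd number of words with probability at least $2^{-r}$. We use induction on the number of blocks; the case of zero blocks is trivial. Choose a content $y$ of the first block for which $J_y=\{v:yv\in J\}$ is nonempty. By induction, an odd number of words of $J_y$ survive in the remaining blocks with probability at least $2^{-(r-1)}$. On this event, fix all coins except the one for $y$. Changing that coin changes the parity of the total, so the total is odd with conditional probability $1/2$. ∎

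The *implicit sketches* consist of $T$ independent random $k$-boxes for each profile $k$. For a prefix $u$, let $\hat p_u(k)$ be the fraction of these $k$-boxes $Y$ for which $|\mathcal L_u\cap Y|$ is odd. Define
$$U(u)=c\cdot\max\big\{2^{|k|}:\hat p_u(k)\ge2\cdot4^{-r-1}\big\},$$
where the maximum of the empty set is 0.

**Lemma 6.2.** *For each $u$, the value $U(u)$ can be computed in time $m\cdot2^{O(\sqrt{\ell\log\ell})}$.*

*Proof.* Fix a box $Y$, and discard from each $Y_i$ the strings that disagree with $u$. After block $i$, store one bit for each state $q$ of the current layer. This bit is the parity of the number of paths from the initial state to $q$ whose label lies in $Y_1\cdots Y_i$.

To process block $i+1$, propagate this vector through its layers once for each $y\in Y_{i+1}$, and add the results modulo 2. All blocks together take time $O(2^bm)$. The bit at the final state is the sum modulo 2, over the remaining words of $Y$, of their numbers of runs. It therefore equals $|\mathcal L_u\cap Y|$ modulo 2. There are $T(b+1)^r$ boxes. ∎

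Our main assumption is that the same boxes are accurate for all prefixes at once:
$$\mathcal E:\qquad\big|\hat p_u(k)-p_{\mathcal L_u}(k)\big|<4^{-r-1}\quad\text{for every prefix }u\text{ and every profile }k.$$

**Proposition 6.3.** *If $\mathcal E$ holds, then every prefix $u$ satisfies*
$$|\mathcal L_u|\le U(u)\le\Lambda\,|\mathcal L_u| .$$
*Moreover, $\mathcal L_u=\emptyset$ implies $U(u)=0$, whether or not $\mathcal E$ holds.*

*Proof.* If $\mathcal L_u=\emptyset$, every parity is even and $U(u)=0$.

Otherwise, the profile given by Lemma 6.1(2) has $\hat p_u(k)>4^{-r}-4^{-r-1}=3\cdot4^{-r-1}$. It takes part in the maximum, so $U(u)\ge c\,2^{|k|}\ge|\mathcal L_u|$.

Conversely, every profile taking part in the maximum has $p_{\mathcal L_u}(k)>4^{-r-1}$. Lemma 6.1(1) then gives $2^{|k|}\le2^{r+2}|\mathcal L_u|$, so $U(u)\le\Lambda|\mathcal L_u|$. ∎

### 6.4 Sampling the next layer

Fix boxes that satisfy $\mathcal E$, so that $U$ is a fixed function, and assume that $\mathcal L\ne\emptyset$. Let $N_0=U(\lambda)$, and let $S_0$ consist of $\kappa$ copies of $\lambda$. Sums over a list count repetitions.

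> **Algorithm 2: from $(N_\alpha,S_\alpha)$ to $(N_{\alpha+1},S_{\alpha+1})$**
>
> 1. For each entry $u$ of $S_\alpha$ and each $a\in\{0,1\}$, form the candidate $ua$ with weight $U(ua)/U(u)$. Let $H$ be the total weight.
> 2. Set $N_{\alpha+1}=N_\alpha H/\kappa$.
> 3. Form $S_{\alpha+1}$ by drawing $\kappa$ candidates independently, with probabilities proportional to their weights.

By induction and Proposition 6.3, every listed word $u$ has $U(u)>0$ and $\mathcal L_u\ne\emptyset$. One of its two extensions then has positive weight, so $H>0$ and the algorithm is well defined.

For a word $u$ with $U(u)>0$, put $q(u)=|\mathcal L_u|/U(u)$. This number lies in $[1/\Lambda,1]$. Define
$$Z_\alpha=\frac{N_\alpha}{\kappa}\sum_{u\in S_\alpha}q(u).$$
Then $Z_0=|\mathcal L|$. The intermediate values $Z_\alpha$ are used only in the analysis. The last one can be computed, because $|\mathcal L_w|=1$ for every $w\in S_\ell$.

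**Proposition 6.4.** *With probability at least $7/8$, we have $|Z_\ell-|\mathcal L||\le\varepsilon|\mathcal L|$.*

*Proof.* Condition on the history up to layer $\alpha$, which determines $H$ and $N_{\alpha+1}$. Let $v$ be one entry of $S_{\alpha+1}$. Candidates of weight zero have no accepted extensions, so
$$\mu:=\mathbb E[q(v)]=\frac1H\sum_{u\in S_\alpha}\sum_{a\in\{0,1\}}\frac{|\mathcal L_{ua}|}{U(u)}=\frac1H\sum_{u\in S_\alpha}q(u).$$
The conditional mean of $Z_{\alpha+1}$ is therefore $N_{\alpha+1}\mu=Z_\alpha$.

Since $1/\Lambda\le q(v)\le1$, we have $\mathrm{Var}(q(v))\le\mu\le\Lambda\mu^2$. The $\kappa$ entries are independent, so the conditional mean of $Z_{\alpha+1}^2$ is at most $(1+\Lambda/\kappa)Z_\alpha^2$.

Iterating over the layers gives $\mathbb E[Z_\ell]=|\mathcal L|$ and
$$\mathrm{Var}(Z_\ell)\le\Big(\big(1+\tfrac{\Lambda}{\kappa}\big)^\ell-1\Big)|\mathcal L|^2\le\big(e^{\varepsilon^2/16}-1\big)|\mathcal L|^2\le\frac{\varepsilon^2}{8}|\mathcal L|^2 .$$
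Chebyshev's inequality completes the proof. ∎

### 6.5 Bounding the probability that the main assumption fails

Hoeffding's inequality [19] states that the average of $T$ independent random variables with values in $[0,1]$ differs from its mean by at least $\eta$ with probability at most $2e^{-2T\eta^2}$.

**Proposition 6.5.** *Condition $\mathcal E$ holds with probability at least $7/8$.*

*Proof.* Take $\eta=4^{-r-1}$. For fixed $u$ and $k$, the inequality in $\mathcal E$ fails with probability at most $2e^{-4\ell-6}$. There are fewer than $2^{\ell+1}$ prefixes, and there are $(b+1)^r\le2^{br}\le2^{2\ell}$ profiles. By the union bound, $\mathcal E$ fails with probability at most $2^{3\ell+2}e^{-4\ell-6}<1/8$. ∎

### 6.6 The main algorithm, its correctness and its complexity

> **Algorithm 3: estimating $|\mathcal L(A)|$**
>
> 1. Draw $T$ random $k$-boxes for every profile $k$. If $U(\lambda)=0$, return 0.
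> 2. Set $N_0=U(\lambda)$, and let $S_0$ consist of $\kappa$ copies of $\lambda$.
> 3. Apply Algorithm 2 for $\alpha=0,\dots,\ell-1$. If $H=0$ at any step, return 0.
> 4. Return $\dfrac{N_\ell}{\kappa}\displaystyle\sum_{w\in S_\ell}\frac1{U(w)}$.

*Proof of Theorem 3.2, counting.* If $\mathcal L=\emptyset$, the algorithm always returns 0. Otherwise, Propositions 6.4 and 6.5 show that its relative error is at most $\varepsilon$ with probability at least $3/4$. The median of $O(\log(2/\delta))$ independent runs has this accuracy with probability at least $1-\delta$.

We may assume that $\varepsilon\ge2^{-\ell}$, since otherwise testing every word takes time $O(2^\ell m)=O(m/\varepsilon)$. Then $\log\kappa$, and the bit lengths of all numbers in a run, are polynomial in $\ell$. A run evaluates $U$ at most $2\kappa\ell+1$ times. By Lemma 6.2, it takes time $m\cdot2^{O(\sqrt{\ell\log\ell})}\varepsilon^{-2}$. ∎

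For generation we follow [2]: we choose a word bit by bit, and then correct its distribution with the rejection step of Jerrum, Valiant and Vazirani [20].

*Proof of Theorem 3.2, generation.* An automaton for $\mathcal L_u$ is obtained by deleting the transitions in the first $|u|$ layers that disagree with $u$. Let $\gamma=1/(8\ell)$. The table of advice has an entry $N(u)$ for each prefix $u$. This entry is an independent estimate of $|\mathcal L_u|$ with relative error $\gamma$ and failure probability $\delta\,2^{-\ell-1}$. Call the table good if all its entries have the stated accuracy. By the union bound, this has probability at least $1-\delta$.

If $N(\lambda)=0$, the generator returns $\bot$. Otherwise it makes up to two attempts of the following kind.

1. Starting from $u=\lambda$, append $\ell$ bits, choosing each bit $a$ with probability $N(ua)/(N(u0)+N(u1))$.
2. Let $w$ be the resulting word, and let $\pi(w)$ be the product of the probabilities used. Output $w$ with probability $1/(2\pi(w)N(\lambda))$.

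If one of these expressions is not a probability, or if neither attempt produces an output, the generator returns **fail**.

Fix a good table. Then $N(u)=0$ exactly when $\mathcal L_u=\emptyset$, so $\bot$ is returned correctly and step 1 always ends in $\mathcal L$. Each probability in step 1 is at least $\frac{1-\gamma}{1+\gamma}\cdot\frac{|\mathcal L_{ua}|}{|\mathcal L_u|}$, and the ratios $|\mathcal L_{ua}|/|\mathcal L_u|$ telescope to $1/|\mathcal L|$. Since $\frac{1+\gamma}{1-\gamma}\le1+3\gamma$ and $\gamma\le1/16$, every $w\in\mathcal L$ satisfies
$$\pi(w)N(\lambda)\ge(1-\gamma)(1+3\gamma)^{-\ell}\ge\tfrac{15}{16}\,e^{-3/8}>\tfrac12 .$$

So step 2 is well defined, and an attempt outputs each $w\in\mathcal L$ with the same probability $1/(2N(\lambda))$. An attempt succeeds with probability at least $1/(2(1+\gamma))\ge8/17$. Both attempts fail with probability at most $(9/17)^2<1/2$.

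The generator consults $O(\ell)$ entries, each of which is computed in time $m\cdot2^{O(\sqrt{\ell\log\ell})}\log(2/\delta)$. ∎

## 7. Concluding Remarks

We have shown that Hamiltonian cycles in undirected graphs can be approximately counted and uniformly generated well below the $2^n$ bound of dynamic programming. Three questions remain.

First, can the base $\sqrt3$ be lowered to the $1.657$ known for decision? By Theorem 3.2, it would suffice to construct a smaller parity automaton for the problem, over the binary alphabet and of length $o(n^2/\log n)$.

Second, is there such an automaton of size $O(c^n)$, with $c<2$, for general directed graphs?

Third, can the factor $2^{O(\sqrt{\ell\log\ell})}$ in Theorem 3.2 be made polynomial in $\ell$ while the dependence on $m$ stays almost linear? This would extend the method to long and narrow dynamic programs, such as those over path decompositions.

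## Appendix A. Proofs of Intermediate Results

### A.1 Proof of Lemma 5.1

Write $[F,F']=FF'+F'F$. This operation is bilinear and symmetric, and $[F,F]=[F,1]=0$. Moreover,
$$(F+F')^2=F^2+F'^2+[F,F'].$$
From the definitions, $x_j^2=\partial_j^2=0$ and $[x_j,\partial_j]=1$. Operators with different indices commute.

We first claim that
$$[D_u,D_v]=1\quad\text{for }u<v<n,\qquad\qquad D_v^2=0\quad\text{for }v<n. \tag{A}$$
Let $u<v<n$ and $j=j(u)$, so that $j<h$. The only multiplication operator in $D_u$ is $x_j$, and $D_v$ contains $\partial_j$. This contributes 1 to $[D_u,D_v]$. The only possible multiplication operator in $D_v$ is $x_{j(v)}$, and $D_u$ does not contain $\partial_{j(v)}$. This is clear if $j(v)>j$. If $j(v)=j$, it holds because $u=2j-1$. So there is no other contribution.

For the squares, the terms of $D_{2j-1}$ commute and square to zero, and the same is true of $D_{n-1}$. For $j<h$ we have $D_{2j}^2=[x_j,\partial_j]+1=0$. This proves (A).

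*Item (1).* The operator $D_n=1$ commutes with everything. By (A), the bracket $[E_C,E_{C'}]$ is the identity times the number of ordered pairs $(u,v)\in C\times C'$ with $u\ne v$ and $u,v\neq n$. That number is
$$|C\setminus\{n\}|\cdot|C'\setminus\{n\}|-|(C\cap C')\setminus\{n\}| .$$
Since $|C|$ and $|C'|$ are even, the product is odd exactly when $n\in C\cap C'$. The whole expression is therefore congruent to $|C\cap C'|$ modulo 2.

*Item (2).* If $u,v<n$, then $E_{uv}^2=D_u^2+D_v^2+[D_u,D_v]+1=0$ by (A). If $v=n$, then $E_{uv}=D_u$, whose square is zero.

*Item (3).* We have $\langle x_jz_I,z_J\rangle=1$ exactly when $I$, $J$ and $\{j\}$ are disjoint and have union $[h-1]$. We have $\langle\partial_jz_I,z_J\rangle=1$ exactly when $I\cap J=\{j\}$ and $I\cup J=[h-1]$. Both conditions are symmetric in $I$ and $J$. Hence $x_j$ and $\partial_j$ are self-adjoint, and so is every $E_C$.

*Item (4).* For $j<h$ we have $E_{\{2j-1,2j\}}=\partial_j$, and $E_{\{n-1,n\}}=\sigma_{h-1}$. All these operators annihilate $z_\emptyset$.

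*Item (5).* After cancellation, $E_{uv}$ is a sum of at most two operators $x_j$ with $j\in\{j(u),j(v)\}$, at most $h-1$ operators $\partial_j$, and possibly the identity. This makes at most $h+2\le n$ terms. Each term maps $z_I$ to zero or to a basis vector $z_J$ with $J\subseteq I\cup\{j(u),j(v)\}$. ∎
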